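\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\Gn}{\Gamma_n}
\newcommand{\Xn}{X^{[n]}}
\newcommand{\ii}{\mathbf i}
\newcommand{\h}{\mathfrak h}
\newcommand{\A}{\mathfrak a}
\newcommand{\pp}{\mathfrak p}
\newcommand{\F}{\mathcal F}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\vac}{|0\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Hilbert schemes and the crepant resolution conjecture]
{Hilbert schemes of points on ADE resolutions and the crepant resolution conjecture}
\author{Claude}
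\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite subgroup $\G$ of $SL_2(\C)$, the equivariant Gromov--Witten theory of the Hilbert scheme of $n$ points on the minimal resolution of $\C^2/\G$ is identified in all genera with that of the wreath product orbifold $[\C^{2n}/\Gn]$. This proves the crepant resolution conjecture of Bryan and Graber for these spaces, including the conjecture of Bryan and Gholampour in type $E$. We deduce explicit isomorphisms between the (quantum) cohomology rings of the Hilbert schemes and the class algebras of wreath products, whether or not $\G$ is cyclic.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\G$ be a finite subgroup of $SL_2(\C)$ and $X$ the minimal resolution of $\C^2/\G$. The Hilbert scheme $\Xn$ is a crepant resolution of $\C^{2n}/\Gn$, where $\Gn=\G^n\rtimes S_n$. Its cohomology ring is abstractly isomorphic to a graded ring $\mathcal G^*_\G(n)$ attached to the class algebra $R(\Gn)$ \cite{EG, GK}. For cyclic $\G$, Qin and Wang \cite{QW}, extending the work of Vasserot \cite{Vas} on the plane, made this isomorphism explicit by means of Heisenberg operators. They also lifted it to an isomorphism between an equivariant cohomology ring of $\Xn$ and $R(\Gn)$ itself. They left open the construction of an explicit map for non-cyclic $\G$.

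These isomorphisms belong to the genus zero, three-point part of the crepant resolution conjecture \cite{Ru, BGr}. The conjecture predicts that the whole equivariant Gromov--Witten theory of $\Xn$ becomes that of $[\C^{2n}/\Gn]$ after analytic continuation in the quantum parameters. For trivial $\G$ it was proved in genus zero by Bryan and Graber \cite{BGr} and in all genera by Pandharipande and Tseng \cite{PT}. For $n=1$ it was made precise by Bryan and Gholampour \cite{BGh}. That case is known in type $A$ \cite{CCIT, Zh, BCR}, and in type $D$ by the work of Hu \cite{Hu} in genus zero and of Brini and Ma \cite{BM} in all genera. In type $E$, to our knowledge, only the three-point part has been established, by Li and Perroni \cite{LP}. For $n\ge2$ and cyclic $\G$, the operators of multiplication by divisors were matched in \cite{MO, Ch, ZZ}, where the remaining genus zero invariants are compared under the generation conjecture of Maulik and Oblomkov. For arbitrary surfaces, Nesterov \cite{Ne} has treated the Hilbert--Chow morphism in the curve classes which it contracts.

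In this paper we prove the conjecture for all $\G$, all $n$ and all genera, as an identity of classes on the moduli spaces of curves (Theorem~\ref{th:main}). Write $\ii=\sqrt{-1}$, and let $\Sigma_j\subset X$ be the exceptional curve attached to the irreducible character $\gamma_j$ of $\G$. The correspondence is
\[
\phi\Big(\prod_l\pp_{-k_l}(b_l)\vac\Big)=\prod_l\ii^{\,k_l-1}\A_{-k_l}(\phi(b_l))\vac,
\qquad \phi(1)=1,\quad \phi(\Sigma_j)=\ii\sqrt{2-\tr}\;\gamma_j,
\]
where $\pp$ and $\A$ denote the Heisenberg operators of the Hilbert schemes and of the wreath products. The quantum parameters are specialized to $q=-1$ and $s_j=\exp(2\pi\ii\gamma_j(1)/|\G|)$. In particular, $\phi$ extends both ring isomorphisms of \cite{QW} to every $\G$ (Theorem~\ref{th:rings}).

We now outline the proof. Like \cite{BCR, PT, BM}, it compares the $R$-matrices given by the Givental--Teleman classification. The first step is the case $n=1$. When $-1\in\G$, the orbifold point is the midpoint of a segment of the axis of a bipartite affine Coxeter element (for this axis cf.\ \cite{Mc}). Along the axis the quantum differential equation reduces to Gauss's equation, in the same way for all types. Bailey's summation theorem then produces the Gamma functions that govern the orbifold. A dimension count extends the result to higher genus.

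The second step compares $\Xn$ with the $n$-th symmetric power of the theory of $X$. We show that commutativity forces the two theories to have the same divisor operators. We then observe that a semisimple theory is determined by its divisor operators and its value at a single point, even if the joint spectrum of these operators is degenerate. This removes the need for the generation conjecture, which we neither use nor prove. The value at a single point is supplied by localization and the theorem of \cite{PT}. We do not address the refinement of the conjecture by integral structures.

Section~\ref{sec:cohft} contains the general results on cohomological field theories. Section~\ref{sec:surface} treats the case $n=1$, and Section~\ref{sec:hilb} compares Hilbert schemes with symmetric powers. The main theorem and the ring isomorphisms are obtained in Section~\ref{sec:main}.

\section{\bf Semisimple cohomological field theories}\label{sec:cohft}

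\subsection{Frames}

Fix a finite-dimensional complex vector space $H$ with a nondegenerate symmetric form $\pair--$ and a vector $1$. A \emph{CohFT} over an integral $\C$-algebra $A$ is a system of maps $\Omega_{g,m}:H^{\otimes m}\to H^*(\Mb_{g,m})\otimes A$ satisfying the symmetry, gluing and unit axioms (cf.\ \cite{Pa}). We write $*$ for the product defined by $\Omega_{0,3}$, and $[\;]_d$ for the part of complex degree $d$. All maps forgetting marked points are denoted by $p$. The \emph{shift} of $\Omega$ by a formal vector $x$ is the CohFT
\[
\Omega^x_{g,m}(v_1,\dots,v_m)=\sum_{k\ge0}\frac1{k!}\,p_*\Omega_{g,m+k}(v_1,\dots,v_m,x,\dots,x).
\]
We say that a derivation $\partial$ of $A$ is \emph{dual to} $a\in H\otimes A$ if the divisor equation $\partial\Omega_{g,m}=p_*\Omega_{g,m+1}(-,a)$ holds for all $g,m$.

Call $\Omega$ \emph{semisimple} if $*$ is semisimple over the algebraic closure of the fraction field of $A$. There is then an orthonormal basis $\{f_j\}$ with $a*f_j=\chi_j(a)f_j$. Setting $h_j=\pair{f_j}1\ne0$, we have $\pair{f_j}a=h_j\chi_j(a)$. By Teleman's theorem \cite{Te}, $\Omega$ is obtained from its degree zero part by Givental's action \cite{Gi} of a unique operator $f_j\mapsto R_j(z)$, where
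\begin{equation}\label{eq:frame}
R_j(z)=\sum_{k\ge0}R_{j,k}z^k,\qquad R_{j,0}=f_j,\qquad \pair{R_i(-z)}{R_j(z)}=\delta_{ij}.
\end{equation}
We call $\{R_j\}$ the \emph{frame} of $\Omega$. We use three standard facts (cf.\ \cite{Te, Pa, PT}).

\begin{enumerate}
\item[(T1)] The classes $\Omega_{g,m}$ are universal polynomials in the $h_j^{-1}$ and the $R_{j,k}$. Conversely, the $R_j$ can be read off from $\Omega_{g,2}|_{\mathcal M_{g,2}}$ for large $g$. They are defined over any ring containing the $h_j^{-1}$ and the coefficients of $\Omega$ and of the $f_j$, compatibly with specialization.
\item[(T2)] If $\partial$ is dual to $a$, then
\begin{equation}\label{eq:flat}
z\,\partial R_j=a*R_j-\chi_j(a)R_j.
\end{equation}
Equivalently, for all $i$ and $k$,
\begin{equation}\label{eq:rec}
\pair{f_i}{\partial R_{j,k}}=(\chi_i(a)-\chi_j(a))\pair{f_i}{R_{j,k+1}}.
\end{equation}
\item[(T3)] Multiplying each $R_j$ by a scalar series $\exp(\sum_{k\ge1}c_{jk}z^{2k-1})$ does not change $\Omega$ in genus zero. If $c_{jk}=0$ for all $k<g$, then by Mumford's formula it changes $[\Omega_{g,1}(v)]_{2g-1}$ by
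\[
\frac{(2g)!}{B_{2g}}\,\mathrm{ch}_{2g-1}(\mathbb E)\sum_jc_{jg}\,h_j^{2-2g}\chi_j(v).
\]
Here $\mathbb E$ is the Hodge bundle, and $\mathrm{ch}_{2g-1}(\mathbb E)\neq0$ on $\Mb_{g,1}$ \cite{FP}.
\end{enumerate}

\subsection{Rigidity and convergence}

The next lemma is a variant of the uniqueness statements for $R$-matrices in \cite{PT}. It makes no assumption on the spectrum of the operators $a_i*$.

\begin{lemma}\label{lem:rigid}
Let $\Omega,\Omega'$ be two CohFTs on $H$.
\begin{enumerate}
\item[(i)] Suppose that both are semisimple, that $\partial$ is dual to $a$ for both, and that multiplication by $a$ is the same for both. Then $C_{jk}=\pair{R_j(-z)}{R'_k(z)}$ is killed by $\partial$, and it vanishes unless $\chi_j(a)=\chi'_k(a)$.
\item[(ii)] Suppose that both are defined over $K[[s_1,\dots,s_l]]$ for a field $K$, and that they are equal and semisimple at $s=0$. Suppose that each $s_i\partial/\partial s_i$ is dual to a vector $a_i$ for both, and that multiplication by $a_i$ is the same for both. Then $\Omega=\Omega'$.
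\end{enumerate}
\end{lemma}

\begin{proof}
Since $a*$ is self-adjoint, \eqref{eq:flat} gives $z\,\partial C_{jk}=(\chi_j(a)-\chi'_k(a))C_{jk}$. If $C_{jk}\ne0$, comparing the lowest powers of $z$ gives $\chi_j(a)=\chi'_k(a)$. This proves (i).

In (ii) we may take $K$ algebraically closed. By Hensel's lemma and (T1), both frames have coefficients in $K[[s]]$, and we can arrange that they agree at $s=0$. By (i), $C_{jk}$ is independent of $s$, so it equals $\delta_{jk}$. Hence the frames agree.
\end{proof}

We shall deduce rationality from uniqueness as follows. Let $L,L'$ be extensions of a field $K$ of characteristic zero. The ring $L\otimes_KL'$ is reduced, so it embeds into the product of its localizations at minimal primes. These localizations are fields, which we call the \emph{composita} of $L$ and $L'$ over $K$. Derivations of $L$ and $L'$ extending the same derivation of $K$ induce a derivation of each compositum. If $f\in L$ and $f'\in L'$ coincide in every compositum, then $f\otimes1=1\otimes f'$, and so $f=f'\in K$.

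\begin{lemma}\label{lem:conv}
Let $\Omega$ be a semisimple CohFT over $\C[[x_1,\dots,x_l]]$. Suppose that $\partial=\sum_ix_i\partial/\partial x_i$ is dual to a vector $a$ such that the entries of $a*$ converge. Then all coefficients of $\Omega$ converge.
\end{lemma}

\begin{proof}
The hypotheses are inherited by the restriction to any line through $0$ whose direction lies outside a certain hypersurface. Suppose that a series $F$ converges on all these lines. By Baire's theorem its homogeneous parts satisfy $|F_d|\le C^{d+1}$ on some ball, hence on the unit ball with a larger $C$, and so $F$ converges. We may therefore assume $l=1$ and work with Puiseux series.

The eigenvalues and the spectral projectors $P$ of $a*$ are algebraic over the convergent series, so they converge. If $Pf_j=f_j$, then $P\partial f_j=0$ by \eqref{eq:rec}. Thus the $f_j$ form a fundamental solution of the system $\partial f=\sum_P(\partial P)Pf$. A system with convergent coefficients and a fundamental solution in formal Puiseux series is regular singular, so the $f_j$ converge.

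Assume that $R_{j,k}$ converges. By \eqref{eq:rec}, $\pair{f_i}{R_{j,k+1}}$ converges when $\chi_i(a)\ne\chi_j(a)$. When $\chi_i(a)=\chi_j(a)$, the same equation gives $\partial\pair{f_i}{R_{j,k+1}}=\pair{\partial f_i}{R_{j,k+1}}$, and the right side involves only components of the first kind. So $R_{j,k+1}$ converges. Now apply (T1).
\end{proof}

\subsection{Symmetric powers}

Let $\F(H)=\bigoplus_n\F_n(H)$ be the Fock space, with vacuum $\vac$, of the Heisenberg algebra
\[
[\A_k(a),\A_l(b)]=k\,\delta_{k,-l}\pair ab .
\]
We give it the bilinear form for which $\vac$ has norm one and $\A_k(a)$ is adjoint to $\A_{-k}(a)$. In $\F_n(H)$ put
\[
a^{[n]}=\frac{\A_{-1}(a)\A_{-1}(1)^{n-1}}{(n-1)!}\vac,\qquad
\tau=\frac{\A_{-2}(1)\A_{-1}(1)^{n-2}}{2\,(n-2)!}\vac,
\]
with $\tau=0$ for $n<2$.

The following construction is modelled on the Gromov--Witten theory of symmetric products (cf.\ \cite{Co}). Let $v_i=\prod_lk_{il}^{-1}\A_{-k_{il}}(b_{il})\vac\in\F_n(H)$ for $1\le i\le m$. Consider the smooth stack \cite{ACV} of possibly disconnected admissible covers of degree $n$ of curves in $\Mb_{g,m}$, with labelled preimages of multiplicities $k_{il}$ over the $i$-th marking and no other branching at smooth points. Let $\mathrm{tar}$ and $\mathrm{src}$ be its maps to the moduli spaces of the target and of the marked source. Define
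\[
S^n\Omega_{g,m}(v_1,\dots,v_m)=\mathrm{tar}_*\,\mathrm{src}^*\,\Omega(\{b_{il}\}),
\]
taking on the right the product over the components of the source. This is a CohFT on $\F_n(H)$ with unit $\A_{-1}(1)^n\vac/n!$. Indeed, the axioms follow from those for $BS_n$ \cite{JK} and from those for $\Omega$, applied at each preimage of a node or of a forgotten point. We write $\widetilde S^n\Omega$ for the shift of $S^n\Omega$ by $u\tau$.

\begin{lemma}\label{lem:sym}
\begin{enumerate}
\item[(i)] A derivation dual to $a$ for $\Omega$ is dual to $a^{[n]}$ for $S^n\Omega$ and for $\widetilde S^n\Omega$. In particular, $S^n(\Omega^x)$ is the shift of $S^n\Omega$ by $x^{[n]}$.
\item[(ii)] $\widetilde S^n(\Omega'\oplus\Omega'')=\bigoplus_{n'+n''=n}\widetilde S^{n'}\Omega'\otimes\widetilde S^{n''}\Omega''$.
\item[(iii)] If $\Omega$ is semisimple, so are $S^n\Omega$ and $\widetilde S^n\Omega$.
\end{enumerate}
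\end{lemma}

\begin{proof}
An additional point of the target, together with one of its preimages, is a point of the universal source curve. This gives (i).

For a direct sum, each component of the source is assigned to one summand, so the cover splits into two covers. This gives (ii) at $u=0$. On each summand $\tau=\tau'\otimes1+1\otimes\tau''$, so by the unit axiom $\partial_u$ is dual to $\tau$ on both sides. This proves (ii).

The product of $S^n\Omega$ depends only on the degree zero part of $\Omega$, which in (iii) is a sum of theories of rank one. In rank one we obtain the class algebra of $S_n$ in a rescaled basis. Now use (ii).
\end{proof}

\section{\bf The minimal resolution and the orbifold}\label{sec:surface}

\subsection{The two theories}

From now on $\G$ is nontrivial, of order $N$, with irreducible characters $\gamma_0=1,\gamma_1,\dots,\gamma_r$ of degrees $d_j$. If $\G$ is cyclic, we take it diagonal and let $T\subset GL_2(\C)$ be the diagonal torus. Otherwise $T$ is the group of scalars. Let $t_1,t_2$ be the tangent weights of $\C^2$, so that $t_1=t_2$ in the non-cyclic case, and put $\hbar=t_1+t_2$.

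Gromov--Witten classes are defined by $T$-localization. Pushing forward to $\C^{2n}/\Gn$ shows that every class below is $(t_1t_2)^{-n}$ times a polynomial in $t_1,t_2$, whose degree is bounded uniformly in the curve class and in the order of the shift. We therefore treat $t_1,t_2$ as nonzero complex numbers. By interpolation, it suffices to prove equality, rationality or convergence for a Zariski dense set of their values.

We have $H=H_T^*(X)=\C1\oplus\h$, where $\h$ is spanned by the exceptional curves $\Sigma_1,\dots,\Sigma_r$. The two summands are orthogonal, and $\pair11=1/(Nt_1t_2)$. By the McKay correspondence, $-\pair{\Sigma_j}{\Sigma_k}$ is the multiplicity of $\gamma_k$ in $(2-\tr)\gamma_j$, and the $\Sigma_j$ are the simple roots of a root system. For cyclic $\G$ we fix the labels so that $\gamma_1$ is the character of the first coordinate axis, $\gamma_j=\gamma_1^j$, and $\Sigma_1$ meets the proper transform of that axis.

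Let $\Omega^X$ be the Gromov--Witten CohFT of $X$ over $\C[[s_1,\dots,s_r]]$. A curve class $\beta=\sum_jm_j\Sigma_j$ has weight $s^\beta=\prod_js_j^{m_j}$. The derivation $\partial_as^\beta=\pair a\beta s^\beta$ is dual to $a\in\h$. By \cite{BGh}, for $a,b\in\h$,
\begin{equation}\label{eq:product}
a*b=Nt_1t_2\pair ab1+(t_1-t_2)\,\delta(a,b)+\frac\hbar2\sum_{\beta>0}\frac{1+s^\beta}{1-s^\beta}\pair a\beta\pair b\beta\,\beta ,
\end{equation}
where the sum is over the positive roots and $\delta:\h\otimes\h\to\h$ is a constant map defined over $\mathbb Q$. (The formula is proved there for $t_1=t_2$. It extends because $\pair{a*b}c$ is linear in $t_1,t_2$ for $c\in\h$, with quantum part divisible by $\hbar$.)

Suppose that $m'$ of the vectors $v_1,\dots,v_m$ lie in $\h$ and the others equal $1$. For $\beta\ne0$ the space of stable maps is compact. Hence the coefficient of $s^\beta$ in $\Omega^X_{g,m}(v_1,\dots,v_m)$ is a polynomial in $t_1,t_2$, of total degree $2g-2+m'$. It vanishes at $t_1=t_2=0$ because $X$ is holomorphic symplectic. Thus
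\begin{equation}\label{eq:bound}
\text{the terms with $\beta\neq0$ have degree at most $2g-3+m'$ on $\Mb_{g,m}$.}
\end{equation}
The term with $\beta=0$ is an integral over $X$ against $e(\mathbb E^\vee\otimes T_X)$, and $c_1(T_X)=\hbar$. So $\Omega=\Omega^X$ satisfies
\begin{equation}\label{eq:norm}
[\Omega_{g,1}(v)]_{2g-1}=-\hbar\pair1v\lambda_g\lambda_{g-1}\qquad\text{if $v=1$ or $g=1$.}
\end{equation}

Let $\Omega^{\mathcal X}$ be the CohFT of $\mathcal X=[\C^2/\G]$. Its state space is the space of class functions on $\G$, each sector corresponding to the characteristic function of its conjugacy class. The map
\[
\phi(1)=1,\qquad\phi(\Sigma_j)=\ii\sqrt{2-\tr}\;\gamma_j
\]
is an isometry, where $1$ denotes the unit of either theory. The \emph{orbifold point} $s^\circ$ is given by $s_j^\circ=\exp(2\pi\ii d_j/N)$.

\subsection{Frames near the walls}

Assume in this subsection that $t_2=\bar t_1$ and $\hbar\ne0$, which is a Zariski dense condition. The vectors $\alpha_j=-\ii\Sigma_j$ span a Euclidean space $\h_\R$. For a root $\beta$ write $\alpha=-\ii\beta$, and put $s^\beta=e^{\pair\beta y}$ with $y\in\h$. The last term of \eqref{eq:product} becomes
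\begin{equation}\label{eq:cot}
\frac\hbar2\sum_{\alpha>0}\cot\frac{\pair\alpha y}2\;\pair a\alpha\pair b\alpha\,\alpha .
\end{equation}
Its poles lie on the \emph{walls} $\pair\alpha y\in2\pi\Z$. For $y\in\h_\R$ off the walls, the product is real on the Euclidean space $\R1\oplus\h_\R$. In particular it is semisimple.

\begin{lemma}\label{lem:wall}
Let $y^*\in\h_\R$, and suppose that the positive roots $\alpha^1,\dots,\alpha^l$ whose walls contain $y^*$ are pairwise orthogonal, where $l\ge0$. The following hold near $y^*$ in $\h$.
\begin{enumerate}
\item[(i)] The $f_j$ are holomorphic, and can be numbered so that $f_j(y^*)\in\C\alpha^j$ for $1\le j\le l$. For these $j$, the form $\chi_j$ has a pole and $h_j$ has a zero along the wall of $\alpha^j$. For the other $j$, both $\chi_j$ and $h_j^{-1}$ are holomorphic.
\item[(ii)] Every local solution $R_j=f_j+O(z)$ of the equations \eqref{eq:flat}, $a\in\h$, extends holomorphically to $y^*$. For $1\le j\le l$ we have $R_j|_{y^*}\in\C[[z]]\alpha^j$.
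\end{enumerate}
\end{lemma}

\begin{proof}
Put $x_i=\pair{\alpha^i}{y-y^*}$ and let $P_i$ be the orthogonal projection onto $\C\alpha^i$. Consider the vector fields $x_i\alpha^i$ and the constant fields $b\in\h_\R$ orthogonal to all the $\alpha^i$. By \eqref{eq:cot}, multiplication by each of them is holomorphic near $y^*$, and multiplication by $x_i\alpha^i$ equals $4\hbar P_i$ along $x_i=0$. At $y^*$ these operators are real and symmetric, and they commute. Their joint spectrum is simple there, since $1$ is a cyclic vector for the operators $b*$ on the common kernel of the $P_i$. So some linear combination $\xi$ of the fields has distinct eigenvalues $\chi_j(\xi)$ near $y^*$, and the $f_j$ are holomorphic. Along $x_i=0$ the holomorphic function $x_i\chi_j(\alpha^i)$ equals $4\hbar\delta_{ij}$. Together with $\pair{f_j}a=h_j\chi_j(a)$, this gives (i).

If $R_{j,k}$ is holomorphic, then \eqref{eq:rec} for $\xi$ shows that $\pair{f_i}{R_{j,k+1}}$ is holomorphic for $i\ne j$. The differential of the remaining component is $\pair{df_j}{R_{j,k+1}}$, which involves only those with $i\ne j$. So $R_{j,k+1}$ is holomorphic. Finally, \eqref{eq:flat} for $x_j\alpha^j$ reads $P_jR_j=R_j$ at $y^*$.
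\end{proof}

\begin{lemma}\label{lem:indep}
For each $k\ge1$, the algebraic functions $h_j^{-2k}$ of $s$ are linearly independent over $\C$.
\end{lemma}

\begin{proof}
We claim that each $\chi_j$ has a branch with a pole along some wall. If not, then for $a\in\h$ the symmetric functions of the branches of $\chi_j(a)$ are Laurent polynomials in $s$. By \eqref{eq:product} they stay bounded as $s$ goes to infinity in generic directions, so they are constant. Thus $\chi_j$ is constant. Taking residues in $\chi_j(a*b)=\chi_j(a)\chi_j(b)$ gives $\chi_j(\beta)=0$ for every root $\beta$. The same equation then reads $Nt_1t_2\pair ab=0$ for all $a,b\in\h$, which is absurd.

Now continue a linear relation to a general real point of a wall along which $\chi_j$ has a pole. By Lemma~\ref{lem:wall}, $h_j^{-2k}$ is the only term that is unbounded there, so its coefficient is zero.
\end{proof}

\begin{proposition}\label{prop:unique}
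\begin{enumerate}
\item[(i)] Let $L\supset\C(s)$ be a field to which the $\partial_a$ extend. Let $\Omega,\Omega'$ be CohFTs over $L$ with product \eqref{eq:product}, for which $\partial_a$ is dual to $a$. Their frames are related by $R'_j=R_j\exp(\sum_kc_{jk}z^{2k-1})$, where all $\partial_a$ kill the $c_{jk}$. If all $c_{j1}$ vanish and both theories satisfy \eqref{eq:norm} for $v=1$, then $\Omega=\Omega'$.
\item[(ii)] The CohFT $\Omega^X$ is defined over $\C(s)$ and is regular at $s^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $\chi_j$ are distinct on $\h$, so the relation between the frames follows from Lemma~\ref{lem:rigid}(i) and \eqref{eq:frame}. Suppose that $g\geq2$ and $c_{jk}=0$ for $k<g$. By (T3) and \eqref{eq:norm}, $\sum_jc_{jg}h_j^{2-2g}=0$. By Lemma~\ref{lem:indep} and the Wronskian criterion, the $h_j^{2-2g}$ are linearly independent over the constants of any differential extension. Hence $c_{jg}=0$, and (i) follows by induction.

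By (T3), the $c_{j1}$ vanish as soon as $\Omega_{1,1}=\Omega'_{1,1}$. So (i) and \eqref{eq:norm} show that the two images of $\Omega^X$ agree in every compositum over $\C(s)$ of two copies of the fraction field of $\C[[s]]$. Thus $\Omega^X$ is rational in $s$. The point $s^\circ$ corresponds to the point $y^\circ\in\h_\R$ with $\pair{\alpha_j}{y^\circ}=2\pi d_j/N$. The highest root is $\sum_{j\ge1}d_j\alpha_j$ and $\sum_{j\ge1}d_j^2=N-1$, so $y^\circ$ lies on no wall. Regularity follows from Lemma~\ref{lem:wall} and (T1).
\end{proof}

\subsection{The Coxeter axis}

In this subsection $-1\in\G$ and $t_1=t_2=1$. We identify $H$ with the space of class functions by $\phi$. The $\gamma_j$ are then orthonormal, and the product of $\Omega^{\mathcal X}$ is convolution.

Write the eigenvalues of $\mathsf g\in\G$ as $e^{\pm2\pi\ii\theta(\mathsf g)}$ with $0\le\theta\le\frac12$. Let $\mu$ be the operator of pointwise multiplication by $\frac12-2\theta$, and put $(\epsilon f)(\mathsf g)=f(-\mathsf g)$. Thus $\epsilon\gamma_j=\sigma_j\gamma_j$ with $\sigma_j=\pm1$. The self-adjoint operators $\mu$ and $\epsilon$ anticommute. So $J=\mu\epsilon$ is skew-adjoint and $e^{\rho J}=\cos(\rho\mu)+\sin(\rho\mu)\epsilon$. For $\sigma=\pm1$ put $\rho_\sigma=-\sigma\pi/2$. With $\alpha_0=-\sum_{j\ge1}d_j\alpha_j$, we have
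\begin{equation}\label{eq:roots}
\alpha_j=2\sin(\pi\theta)\,\gamma_j=\sqrt2\,e^{\rho_\sigma J}\gamma_j\qquad(0\le j\le r,\ \sigma=\sigma_j).
\end{equation}

Let $v=2\epsilon1$, which is twice the characteristic function of $-1$, and consider the line $y(\rho)=y^\circ+\rho v$. Since $\pair{\alpha_j}v=4\sigma_jd_j/N$, the affine simple roots $2\pi\delta_{j0}+\pair{\alpha_j}y$ take the values $4d_j(\frac\pi2+\sigma_j\rho)/N$ on it. So the segment $|\rho|<\pi/2$ lies inside the fundamental alcove. Its endpoint $y(\rho_\sigma)$ lies exactly on the walls of the $\alpha_j$ with $\sigma_j=\sigma$, and these roots are pairwise orthogonal by \eqref{eq:roots}.

\begin{lemma}\label{lem:axis}
The operator $M(\rho)$ of multiplication by $v$ at $y(\rho)$ equals
\[
\widetilde M(\rho)=e^{\rho J}\,\frac{2(\epsilon-\sin\rho)}{\cos\rho}\,e^{-\rho J}=\frac{2(e^{2\rho J}\epsilon-\sin\rho)}{\cos\rho}.
\]
\end{lemma}

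\begin{proof}
Let $w_\sigma$ be the product of the reflections in the $\alpha_j$ with $\sigma_j=\sigma$. By \eqref{eq:roots}, $w_\sigma=-\sigma e^{2\rho_\sigma J}\epsilon$, and so $w_\sigma v=-v$. The product \eqref{eq:product} is invariant under the affine Weyl group, whence
\[
M(2\rho_\sigma-\rho)=-w_\sigma M(\rho)w_\sigma .
\]
A direct computation shows that $\widetilde M$ satisfies the same two identities. Both functions have only real poles, and none with $|\rho|<\pi/2$. At $\rho_\sigma$ both have a simple pole with residue $2(1-w_\sigma)$. Both are bounded for $|\operatorname{Im}\rho|\ge1$, since the eigenvalues of $\mu$ lie in $[-\frac12,\frac12]$. Hence $M-\widetilde M$ is a bounded entire function, and so it is constant.

To find the constant, take the even parts in $\rho$ and let $\rho\to\ii\infty$. For $M$ the cotangent terms cancel in the limit, leaving $f\mapsto N\pair1fv+N\pair vf1$. The even part of $\widetilde M$ is $2\cos(2\rho\mu)\epsilon/\cos\rho$. It tends to $2\epsilon$ followed by restriction to $\{\pm1\}$, which is the same operator. So the constant is zero.
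\end{proof}

\begin{proposition}\label{prop:genus0}
The CohFTs $\Omega^X|_{s=s^\circ}$ and $\Omega^{\mathcal X}$ have the same genus zero potential.
\end{proposition}

\begin{proof}
Fix $0\le j\le r$ and put $\sigma=\sigma_j$. By Lemma~\ref{lem:wall}, some member $R_j$ of the frame of $\Omega^X$ is holomorphic along the segment up to $\rho_\sigma$, where it takes the value $c_j(z)e^{\rho_\sigma J}\gamma_j$ for a scalar series $c_j(z)$. The eigenvalue $\chi_j(v)$ has a pole there, so it is $2(\sigma-\sin\rho)/\cos\rho$ by Lemma~\ref{lem:axis}. Write $R_j=e^{\rho J}(G_++G_-)$ with $\epsilon G_\pm=\pm\sigma G_\pm$, and let a prime denote $\sigma\,d/d\rho$. Equation \eqref{eq:flat} for $a=v$ becomes
\[
G_+'=\mu G_-,\qquad z(G_-'+\mu G_+)=-\frac{4G_-}{\cos\rho}.
\]
A solution in power series in $z$ that is holomorphic at $\rho_\sigma$ is determined by $G_+(\rho_\sigma)$. Indeed, the second equation gives each coefficient of $G_-$ from the preceding ones, and the first then gives that of $G_+$. Put
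\[
F={}_2F_1(\mu,-\mu;\kappa;\xi),\qquad \kappa=\frac12+\frac2z,\qquad \xi=\frac{1+\sigma\sin\rho}2 .
\]
This is a power series in $z$ whose coefficients are polynomials in $\mu^2$ and $\xi$, and $F'$ is divisible by $\mu^2$. The hypergeometric equation reads $F''+4F'/(z\cos\rho)+\mu^2F=0$, and $F=1$ at $\rho_\sigma$. Therefore $G_+=c_jF\gamma_j$ and $G_-=c_j\mu^{-1}F'\gamma_j$.

At $\rho=0$ we have $\xi=\frac12$ and $F'=\xi\,dF/d\xi$. Thus $R_j|_{s^\circ}=c_j\,{}_2F_1(1+\mu,-\mu;\kappa;\frac12)\gamma_j$. Bailey's theorem \cite[\S2.4]{Ba} gives
\[
{}_2F_1\big(1+\mu,-\mu;\kappa;\tfrac12\big)=
\frac{\boldsymbol\Gamma(\frac1z+\frac14)\,\boldsymbol\Gamma(\frac1z+\frac34)}{\boldsymbol\Gamma(\frac1z+\theta)\,\boldsymbol\Gamma(\frac1z+1-\theta)},
\]
where Euler's function $\boldsymbol\Gamma$ is expanded by Stirling's formula. (The coefficients on both sides are polynomials in $\mu$, so this identity of formal series follows from the terminating case $\mu\in\Z$.) Hence $R_j|_{s^\circ}$ is a scalar series times
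\begin{equation}\label{eq:tseng}
\exp\Big(-\sum_{k\ge1}\frac{B_{2k}(\theta)}{k(2k-1)}z^{2k-1}\Big)\gamma_j ,
\end{equation}
where $B_{2k}(\theta)$ is the Bernoulli polynomial. The leading terms $\gamma_j$ are distinct, so we have found the whole frame.

On the other hand, the $\gamma_j$ form the orthonormal eigenbasis for convolution. By Tseng's quantum Riemann--Roch theorem \cite{Ts}, the genus zero potential of $\mathcal X$ is that of the CohFT with frame \eqref{eq:tseng}. The proposition now follows from \eqref{eq:frame} and (T3).
\end{proof}

\subsection{The correspondence for surfaces}

\begin{theorem}\label{th:surface}
For every $\G$, the CohFT $\Omega^X$ is rational in $s$ and regular at $s^\circ$. Under the substitution $s_j=s_j^\circ e^{\pair{\Sigma_j}x}$, $x\in\h$, the map $\phi$ identifies it with the shift of $\Omega^{\mathcal X}$ by $\phi(x)$.
\end{theorem}

\begin{proof}
We may assume that $t_2=\bar t_1$ and $\hbar\neq0$. The first assertion is Proposition~\ref{prop:unique}(ii). By the divisor equation, the expansion of $\Omega^X$ in $x$ is the shift of $\Omega^X|_{s^\circ}$ by $x$. The two shifted theories have the same product. For cyclic $\G$ this is the theorem of \cite[Appendix~A]{CCIT}, which verifies the change of variables of \cite{BGr}. A non-cyclic $\G$ contains $-1$, so in that case it follows from Proposition~\ref{prop:genus0} and homogeneity.

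We can therefore apply Proposition~\ref{prop:unique}(i) over the fraction field of $\C[[x]]$. The $c_{j1}$ are complex numbers, so by (T3) their vanishing can be tested at $x=0$. It thus suffices to verify \eqref{eq:norm} for the shift of $\Omega^{\mathcal X}$ when $v=1$, and for $\Omega^{\mathcal X}$ itself when $g=1$.

Let $v=1$. The trivial $\G$-covers contribute $e(\mathbb E^\vee\otimes\C^2)/(Nt_1t_2)$, which gives the right side of \eqref{eq:norm}. Consider a component with nontrivial monodromy and $k$ twisted markings. No nontrivial element of $\G$ fixes a nonzero vector, so this component contributes the equivariant Euler class of the bundle $E$ with fibre $(H^1(\widetilde C,\mathcal O)\otimes\C^2)^\G$, where $\widetilde C$ is the cover. Its rank is $2g-2+k$. After the $k$ markings are forgotten, the contribution has degree at most $2g-2$, as required.

Now let $g=1$ and let $v$ be a twisted sector. Then $E$ is a line bundle on a complete curve, and we must show that it has degree zero. Over the locus of smooth covers, $(H^1(\widetilde C,\C)\otimes\C^2)^\G$ is a local system of rank two. It carries a nondegenerate symmetric form, the product of two symplectic forms. The Hodge subbundle $E^\vee$ is an isotropic line in it, and is therefore flat. At the boundary the Gauss--Manin connection has logarithmic poles with nilpotent residues, and $E^\vee$ extends as a subbundle. The residues on $E^\vee$ thus vanish, and $\deg E=0$.
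\end{proof}

\begin{remark}
For $t_1=t_2=t$, the third derivative of the genus zero potential of $[\C^2/\G]$ at $\phi(x)$, in the directions $\phi(a),\phi(b),\phi(c)\in\phi(\h)$, is therefore
\[
t\sum_{\alpha>0}\cot\frac{\pair\alpha{y^\circ+x}}2\;\pair a\alpha\pair b\alpha\pair c\alpha .
\]
This is the formula conjectured in \cite{BGh}. Its value at $x=0$ is the theorem of \cite{LP}, proved there type by type.
\end{remark}

\section{\bf Hilbert schemes and symmetric powers}\label{sec:hilb}

\subsection{Heisenberg algebra and divisors}

Let $\pp_{-k}(b)$ be Nakajima's creation operators, with the conventions of \cite{MO}. We identify $H^*_T(\Xn)$ with $\F_n(H)$ isometrically by setting
\begin{equation}\label{eq:nak}
\pp_{-k}(b)=\ii^{\,k-1}\A_{-k}(b),\qquad k>0.
\end{equation}
The first Chern class of the tautological bundle is then $D=-\ii\tau$. Let $\{\omega_j\}$ be the basis of $\h$ dual to $\{\Sigma_j\}$. We weight a curve class by $q$ raised to its $D$-degree and by $s_j$ raised to its $\omega_j^{[n]}$-degree. This defines the CohFT $\Omega^{\Xn}$ over $\C((q))[[s]]$.

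Put $q=-e^{\ii u}$, and fix a compositum $K$ of $\C((q))$ and $\C((u))$ over $\C(q)$. Both $\Omega^{\Xn}$ and $\widetilde S^n\Omega^X$ are then CohFTs over $K[[s]]$. For both, $\partial_u=\ii q\partial_q$ is dual to $\tau$ and $\partial_a$ is dual to $a^{[n]}$.

We need two known results. The first is the theorem of Pandharipande and Tseng \cite{PT}, whose proof identifies the two $R$-matrices; see \cite[\S4.5]{Pa} for rationality at the level of classes. It states that, for any nonzero weights on $\C^2$, the CohFT of $(\C^2)^{[n]}$ is defined over $\C(q)$ and
\begin{equation}\label{eq:PT}
\Omega^{(\C^2)^{[n]}}=\widetilde S^n\Omega^{\C^2}.
\end{equation}

The second is the formula of Maulik and Oblomkov \cite{MO}. It is their main theorem in type $A$, and it is extended to types $D$ and $E$ at the end of their paper by an argument of Bryan. Let $M'_\tau$ and $M'_a$ be the operators on $\F(H)$ of quantum multiplication by $\tau$ and $a^{[n]}$ for the Hilbert schemes. On each $\F_n(H)$ they are rational in $(q,s)$. Moreover, $M'_a|_{s=0}$ is independent of $q$, and
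\begin{gather*}
M'_\tau=M'_\tau|_{s=0}+\partial_u\Theta,\qquad M'_a=M'_a|_{s=0}+\partial_a\Theta,\\
\Theta=\hbar\sum_{\beta>0}\sum_{k\in\Z}{:}e_{-\beta}(k)e_\beta(-k){:}\,\log\big(1-(-q)^ks^\beta\big).
\end{gather*}
Here the $e_\beta(k)$ are the root vectors of the affine Lie algebra, acting in the basic representation. The vertex operator construction \cite{FK} turns this into
\begin{equation}\label{eq:theta}
\Theta=\hbar\sum_{\beta>0}\sum_{d\ge1}\frac{s^{d\beta}\,(V_{d,\beta}-1)}{4d\sin^2(du/2)},
\end{equation}
where $V_{d,\beta}$ is the coefficient of $w^0$ in
\[
{:}\exp\Big(\sum_{k\ne0}\frac{2\sin(kdu/2)}k\,\A_k(\beta)w^{-k}\Big){:}\,.
\]

\subsection{Comparison of the divisor operators}

Let $M_\tau$ and $M_a$ be the operators of multiplication by $\tau$ and $a^{[n]}$ for the theories $\widetilde S^n\Omega^X$. Let $\{e_i\}$ and $\{e^i\}$ be dual bases of $H$ adapted to the decomposition $\C1\oplus\h$. Call an operator on $\F(H)=\F(\C1)\otimes\F(\h)$ \emph{reduced} if it acts through the second factor and kills $\vac$.

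\begin{lemma}\label{lem:wick}
We have $M_\tau=\partial_u\Phi$ and $M_a=M_a|_{u=0}+\partial_a\Phi$, where $\Phi|_{u=0}=0$ and $\Phi-\Phi|_{s=0}$ is reduced. Furthermore,
\begin{equation}\label{eq:u0}
M_a|_{u=0}=\sum_{k>0}\sum_i\A_{-k}(a*e_i)\,\A_k(e^i).
\end{equation}
\end{lemma}

\begin{proof}
A cover of $\mathbb P^1$ branched only over $0$ and $\infty$ is a union of cyclic covers, and $a^{[n]}$ places $a$ on one sheet. This gives \eqref{eq:u0}. Define
\[
\pair{\Phi v}w=\sum_{l\ge1}\frac{u^l}{l!}\int_{\Mb_{0,l+2}}S^n\Omega^X_{0,l+2}(v,w,\tau,\dots,\tau).
\]
The formulas for $M_\tau$ and $M_a$ follow from the definitions and Lemma~\ref{lem:sym}(i).

The integral is taken over an $(l-1)$-dimensional space of covers with $l$ simple branch points besides $0$ and $\infty$. All insertions over these $l$ points equal $1$. A component of the source containing no simple ramification point is a cyclic cover, and contributes the pairing of its two insertions. Consider instead a component of genus $g$ with $l'\ge1$ simple ramification points and $m$ points over $\{0,\infty\}$, so that $l'=2g-2+m$. It contributes the pull-back of $\Omega^X_{g,m}$ under a map whose image has dimension at most $l'-1$, because the cover can be rescaled by $\C^*$. Hence only covers with exactly one component of the second kind contribute.

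By Wick's rule, $\Phi$ is therefore a sum, independent of $n$, of normally ordered monomials $\A_{k_1}(e_{i_1})\cdots\A_{k_m}(e_{i_m})$ with $\sum k_l=0$. The coefficient of such a monomial is a combination of integrals of the classes $\Omega^X_{g,m}(e^{i_1},\dots,e^{i_m})$ over cycles of dimension $2g-3+m$. By \eqref{eq:bound}, its terms of positive degree in $s$ vanish unless all the $e_{i_l}$ lie in $\h$.
\end{proof}

\begin{proposition}\label{prop:div}
If $\Omega^{\Xn}$ and $\widetilde S^n\Omega^X$ agree at $s=0$ for all $n$, then $M'_\tau=M_\tau$ and $M'_a=M_a$ for all $a\in\h$.
\end{proposition}

\begin{proof}
By \eqref{eq:theta}, $\Theta$ is reduced and regular at $u=0$, with
\[
\Theta|_{u=0}=\hbar\sum_{\beta>0}\sum_{d\ge1}\frac{s^{d\beta}}d\sum_{k>0}\A_{-k}(\beta)\A_k(\beta).
\]
So the hypothesis, \eqref{eq:product} and \eqref{eq:u0} give $M'_a|_{u=0}=M_a|_{u=0}$. The reduced operator $\Psi=(\Phi-\Phi|_{s=0})-(\Theta-\Theta|_{u=0})$ vanishes at $u=0$ and satisfies
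\[
M_\tau-M'_\tau=\partial_u\Psi,\qquad M_a-M'_a=\partial_a\Psi .
\]
Suppose that $\Psi=u^l\Psi_l+O(u^{l+1})$ with $l\ge1$. Both quantum products are commutative and associative, so
\[
0=[M_\tau,M_a]-[M'_\tau,M'_a]=[\partial_u\Psi,M_a]+[M'_\tau,\partial_a\Psi].
\]
The coefficient of $u^{l-1}$ shows that $\Psi_l$ commutes with $M_a|_{u=0}$. By \eqref{eq:u0}, the latter is the sum of
\[
Nt_1t_2\sum_{k\ne0}\A_{-k}(1)\A_k(a)
\]
and an operator on $\F(\h)$. The identity and the $\A_k(1)$ are linearly independent on $\F(\C1)$. Hence $\Psi_l$ commutes with every $\A_k(a)$, $a\in\h$. Since it kills $\vac$, it is zero. Thus $\Psi=0$.
\end{proof}

\subsection{Comparison in all genera}

\begin{theorem}\label{th:hilb}
Each coefficient of $\Omega^{\Xn}$, as a series in $s$, is a rational function of $q$ that is regular at $q=-1$. Under \eqref{eq:nak} and the substitution $q=-e^{\ii u}$,
\[
\Omega^{\Xn}=\widetilde S^n\Omega^X .
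\]
\end{theorem}

\begin{proof}
Since the compositum $K$ is arbitrary, it suffices to prove the equality over $K[[s]]$. We treat two cases in turn.
\begin{enumerate}
\item[(a)] $\G$ is cyclic and $t_1,t_2$ are generic. Then $X^T$ is finite. Put $s'=s$.
\item[(b)] $\G$ is not cyclic. Then $X^T$ consists of isolated points and of the curve $\Sigma_\star$ at the trivalent node. Let $s'$ consist of the variables other than $s_\star$.
\end{enumerate}
By interpolation, (a) implies the theorem for cyclic $\G$ and all $t_1,t_2$. In particular it covers $T^*\mathbb P^1$ with $T$ scaling the fibres, which is the case $\G=\{\pm1\}$, $t_1=t_2$.

Let $Y$ be the total space of the normal bundle of $X^T$. It is a disjoint union of copies of $\C^2$ with nonzero weights and, in case (b), of one copy of $T^*\mathbb P^1$. Neighbourhoods of the fixed loci in $X$ and in $Y$ are equivariantly isomorphic; for $\Sigma_\star$, its attracting set is a line bundle over it. Localization thus identifies the cohomology of $\Xn$ with that of $Y^{[n]}$, compatibly with Nakajima's operators.

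Consider a $T$-fixed stable map to $\Xn$ of degree zero in $s'$. The supports of the corresponding subschemes sweep out a compact invariant subset of $X$ that contains no curve other than $\Sigma_\star$. This subset lies in $X^T$. So the fixed loci and their obstruction theories are the same for $\Xn$ and $Y^{[n]}$. Virtual localization \cite{GP} gives
\[
\Omega^{\Xn}|_{s'=0}=\Omega^{Y^{[n]}},\qquad\text{and in particular}\qquad\Omega^X|_{s'=0}=\Omega^Y .
\]
Now $Y^{[n]}$ is a disjoint union of products of Hilbert schemes of the components of $Y$. For each component the theorem holds, by \eqref{eq:PT} or, in case (b), by (a). The product formula \cite{Be} and Lemma~\ref{lem:sym}(ii) then give $\Omega^{Y^{[n]}}=\widetilde S^n\Omega^Y$.

Thus our two CohFTs agree at $s'=0$ for all $n$. By Proposition~\ref{prop:div} they have the same operators of multiplication by the $\omega_j^{[n]}$. At $s'=0$ they are semisimple over $K$ in case (a), and over $K((s_\star))$ in case (b). This follows from Lemma~\ref{lem:sym}(iii), since the theories of $\C^2$ and of $T^*\mathbb P^1$ are semisimple. Lemma~\ref{lem:rigid}(ii), applied to the variables $s'$, completes the proof.
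\end{proof}

\begin{remark}
In case (b) the quantum product is not semisimple at $s=0$, which is why $s_\star$ is inverted. The same device is used for $n=1$ in \cite{BM}.
\end{remark}

\section{\bf The crepant resolution correspondence}\label{sec:main}

\subsection{Wreath product orbifolds}

A conjugacy class of $\Gn$ is given by the lengths $k_l$ of its cycles and the classes $c_l$ in $\G$ of their cycle products. We identify the corresponding sector of $\mathcal X_n=[\C^{2n}/\Gn]$ with the vector
\[
\frac1{|\mathrm{Aut}\{(k_l,c_l)\}|}\prod_l\frac1{k_l}\A_{-k_l}(1_{c_l})\vac
\]
in the Fock space on the sectors $1_c$ of $\mathcal X$. The $\A_k$ then become the usual Heisenberg operators on the class functions of wreath products (cf.\ \cite{QW}).

\begin{lemma}\label{lem:wreath}
The CohFT of $\mathcal X_n$ is $S^n\Omega^{\mathcal X}$.
\end{lemma}

\begin{proof}
A principal $\Gn$-bundle on a curve is the same as an $n$-sheeted cover together with a principal $\G$-bundle on the cover. The vector bundle associated with $\C^{2n}$ is the direct image of the one associated with $\C^2$. So, after the preimages of the markings are labelled, the space of maps to $B\Gn$ maps birationally onto the fibre product of the space of covers and the space of maps from the source to $B\G$. This map is compatible with the Euler classes that define the two theories. The space of maps to $B\G$ is flat over the moduli space of curves \cite{ACV}, so the lemma follows by base change.
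\end{proof}

Using \eqref{eq:nak}, we extend $\phi$ to an isometry from $H_T^*(\Xn)$ onto the state space of $\mathcal X_n$:
\begin{equation}\label{eq:phi}
\phi\Big(\prod_l\pp_{-k_l}(b_l)\vac\Big)=\prod_l\ii^{\,k_l-1}\A_{-k_l}(\phi(b_l))\vac .
\end{equation}
Choose an integer $\nu$ such that $D+\nu\sum_j\omega_j^{[n]}$ is ample relative to $\C^{2n}/\Gn$, and put $\tilde s_j=q^{-\nu}s_j$. Then $\Omega^{\Xn}$ is a power series in $q$ and $\tilde s$.

\begin{theorem}\label{th:main}
Let $\G$ be any nontrivial finite subgroup of $SL_2(\C)$ and let $n\ge1$. For all $g,m$ with $2g-2+m>0$, the series $\Omega^{\Xn}_{g,m}(v_1,\dots,v_m)$ converge near $q=\tilde s=0$. They continue analytically, along a common path, to the point $(q,s)=(-1,s^\circ)$. Under the substitution
\[
q=-e^{\ii u},\qquad s_j=\exp\Big(\frac{2\pi\ii d_j}N+\pair{\Sigma_j}x\Big),\quad x\in\h,
\]
their Taylor series at this point are
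\[
\sum_{k\ge0}\frac1{k!}\,p_*\Omega^{\mathcal X_n}_{g,m+k}\big(\phi(v_1),\dots,\phi(v_m),\zeta,\dots,\zeta\big),\qquad \zeta=\phi(u\tau+x^{[n]}).
\]
\end{theorem}

\begin{proof}
We may assume that $t_2=\bar t_1$ and $\hbar\ne0$. By Theorem~\ref{th:hilb}, the $\tilde s$-coefficients of $\Omega^{\Xn}$ are rational in $q$ and regular at $q=0$ and $q=-1$. Its expansion at $(q,s)=(-1,0)$ is $\widetilde S^n\Omega^X$. By Theorem~\ref{th:surface}, the $u$-coefficients of the latter are rational in $s$ and regular at $s=0$ and $s=s^\circ$. Their expansions at $s^\circ$ form the series in the statement, by Theorem~\ref{th:surface} and Lemmas~\ref{lem:sym}(i) and~\ref{lem:wreath}.

It remains to see that these re-expansions amount to an analytic continuation. Choose a path that runs inside $\{\tilde s=0\}$ from $q=0$ to $q=-1$, and then inside $\{q=-1\}$ from $s=0$ to $s=s^\circ$. It can be chosen independently of $t_1,t_2$, so as to avoid the poles of the countably many rational functions just mentioned. Expanding at a point of the path gives a CohFT over the completed local ring of that point. It is semisimple, because the discriminant of its product is a nonzero series by Lemma~\ref{lem:sym}(iii).

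The Euler derivation at the point is dual to a combination of $\tau$ and the $\omega_j^{[n]}$ with holomorphic coefficients. The entries of $M'_\tau$ and $M'_a$ are rational functions whose expansions are power series, so these expansions converge. By Lemma~\ref{lem:conv}, the CohFT converges at every point of the path. The germs at nearby points have the same Taylor coefficients in $\tilde s$, or in $u$, and hence continue one another.
\end{proof}

\subsection{The isomorphisms of rings}

For $\mathsf g\in\Gn$, let $\|\mathsf g\|$ be half the codimension of its fixed space in $\C^{2n}$. This degree filters the class algebra $R(\Gn)$, and $\mathcal G_\G^*(n)$ is the associated graded ring, as in \cite{QW}. We regard sectors as characteristic functions of conjugacy classes.

\begin{theorem}\label{th:rings}
For every $\G$ and $n$, the map \eqref{eq:phi} has the following properties.
\begin{enumerate}
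\item[(i)] It is an isometric ring isomorphism from the equivariant quantum cohomology of $\Xn$ at $(q,s)=(-1,s^\circ)$ onto the equivariant Chen--Ruan ring of $\mathcal X_n$. For $t_1=t_2=1$ the target is $R(\Gn)$.
\item[(ii)] It is an isomorphism of graded rings $H^{2*}(\Xn)\to\mathcal G_\G^*(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is the case $(g,m)=(0,3)$, $u=x=0$ of Theorem~\ref{th:main}. Let $t_1=t_2=t$. The Chen--Ruan product is then induced by
\[
1_{\mathsf g}\cdot1_{\mathsf h}=t^{\|\mathsf g\|+\|\mathsf h\|-\|\mathsf{gh}\|}\,1_{\mathsf{gh}}
\]
(cf.\ \cite{LP}). This gives $R(\Gn)$ at $t=1$ and $\mathcal G^*_\G(n)$ at $t=0$. The map $\phi$ preserves degrees and does not involve $t$. The structure constants of the quantum product in the Nakajima basis are polynomials in $t$, since the evaluation maps are proper. Their quantum parts vanish at $t=0$, since $\Xn$ is holomorphic symplectic. Setting $t=0$ proves (ii).
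\end{proof}

\begin{remark}
Part (ii) supplies the explicit map asked for in \cite{QW}. For the ordinary cohomology ring, compare \cite{LQW} on the Hilbert--Chow morphism and \cite{Ma} on wreath products of abelian groups. If $\G$ is cyclic and $t_1=-t_2$, the quantum corrections vanish and the Chen--Ruan ring is $R(\Gn)$ in a rescaled basis. So (i) recovers the identification in \cite{QW} of the equivariant cohomology ring with the class algebra. For non-cyclic $\G$ the quantum corrections cannot be omitted. Indeed, $\Sigma_\star^{[n]}\cong\mathbb P^n$ is fixed by $T$, so the classical equivariant ring has nilpotent elements at $t=1$.
\end{remark}

\end{document}
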